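\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheorem{Lemma}[Theorem]{Lemma}

\newcommand{\eps}{\varepsilon}
\newcommand{\ys}{y^*}
\newcommand{\PR}{\mathbb P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\Uf}{U^{\rm f}}
\newcommand{\Ub}{U^{\rm b}}
\newcommand{\tp}{{\rm top}}
\newcommand{\sd}{{\rm side}}

\begin{document}
\title[The critical surface fugacity of the $O(n)$ loop model]
{The critical fugacity for surface adsorption in the honeycomb $O(n)$ loop
model is $1+2/\sqrt{2-n}$ for $1\le n\le 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1995, Batchelor and Yung predicted that the critical $O(n)$ loop model on
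the honeycomb half-plane has a surface transition when the fugacity $y$ of
the boundary vertices equals $\ys=1+2/\sqrt{2-n}$. Beaton, Bousquet-M\'elou,
de Gier, Duminil-Copin and Guttmann proved this for $n=0$, where there are
no loops.

We prove that $\ys$ is the adsorption threshold for every $n\in[1,2]$. The
model has a unique half-plane limit. For $y>\ys$ this limit contains an
infinite path, which occupies a positive fraction of the surface. For
$y\le\ys$ it contains none, and the transition is continuous. At $y=\ys$,
infinitely many loops touch the surface on both sides of any given point.
The critical fugacities of strips also converge to $\ys$.

The proof rests on an identity for a parafermionic observable with three
boundary legs, and on an entropy argument which shows that two surface
phases never coexist.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The $O(n)$ loop model was introduced in~\cite{DMNS} as a graphical relative
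of the $n$-vector model. A configuration $\gamma$ is a family of disjoint
self-avoiding loops on the honeycomb lattice. We work in a half-plane with a
zig-zag boundary, and call its vertices of degree two \emph{surface
vertices}. The partition function of a finite region is
\begin{equation}\label{eq:Z}
Z=\sum_\gamma x^{|\gamma|}\,y^{c(\gamma)}\,n^{\ell(\gamma)},
\end{equation}
where $\gamma$ has $\ell(\gamma)$ loops and visits $|\gamma|$ vertices, of
which $c(\gamma)$ are surface vertices. The same weight is used when
$\gamma$ also contains paths with prescribed ends.

Nienhuis~\cite{N82} predicted that for $n\in[-2,2]$ the bulk is critical at
\[
x_{\rm c}(n)=1\Big/\sqrt{2+\sqrt{2-n}}.
\]
Duminil-Copin and Smirnov~\cite{DCS} confirmed this for self-avoiding walks
($n=0$). For $n\in[1,2]$, Duminil-Copin, Glazman, Peled and
Spinka~\cite{DGPS} found a positive association property, and used it to
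prove that there are loops at all scales when $x=x_{\rm c}(n)$.

When the bulk is critical, the surface is expected to have a transition of
its own. For small $y$, large loops should stay away from it. For large $y$,
a single loop should run along all of it. These are the \emph{ordinary} and
\emph{extraordinary} phases, and the point between them is called
\emph{special}; see~\cite{BC,DJS}. Its location was predicted in~\cite{BY}
on the basis of integrability, and is recorded as Conjecture~1
in~\cite{BBDDG}.

\begin{Conjecture}[\textbf{Batchelor and Yung}]\label{conj}
For $n\in[-2,2]$ and $x=x_{\rm c}(n)$, the surface transition takes place at
\[
\ys=1+\frac2{\sqrt{2-n}} .
\]
\end{Conjecture}

Beaton, Bousquet-M\'elou, de Gier, Duminil-Copin and Guttmann~\cite{BBDDG}
found an identity, valid for all these $n$, in which one coefficient changes
sign at $\ys$. They deduced the case $n=0$ of the conjecture. That result
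has been carried over to self-avoiding walks on the rotated
lattice~\cite{Beaton} and on rhombic tilings~\cite{GM}. For $n=1$, the loops
are Ising domain walls and $y$ is a boundary magnetic field, of the kind
studied in~\cite{MW}, which vanishes at $\ys=3$. No such symmetry is
available for other $n>0$, and to our knowledge the conjecture was open for
all of them.

In this paper we locate the adsorption transition for all $n\in[1,2]$. We
set $\ys=\infty$ when $n=2$.

\begin{Theorem}\label{thm:main}
Let $1\le n\le2$, $x=x_{\rm c}(n)$ and $y>0$. Consider the loop model in a
half-disc, either with no path or with one path joining the two ends of the
diameter. As the radius grows, both measures converge to the same
translation invariant measure $\PR_y$. The following hold $\PR_y$-almost
surely.
\begin{itemize}
\item[(i)] If $y\le\ys$, there is no infinite path.
\item[(ii)] If $y>\ys$, there is exactly one infinite path, and it visits a
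deterministic fraction $\theta(y)>0$ of the surface vertices.
\item[(iii)] If $y=\ys$, infinitely many loops visit the surface on both
sides of the origin.
\end{itemize}
Moreover, the probabilities of local events are continuous in $y$, and
$\theta(y)\to0$ as $y\downarrow\ys$.
\end{Theorem}

For $n=0$, the critical fugacity is characterised in~\cite{BBDDG} as the
limit of the critical fugacities of strips. This criterion gives the same
answer here. Let $B_T(y)$ be the weight of configurations containing a
bridge across a strip of height $T$ with one weighted side, divided by the
weight of configurations with loops only (see~\eqref{eq:BT}). Set
$y_T=\sup\{y:B_T(y)<\infty\}$.

\begin{Theorem}\label{thm:strip}
Let $1\le n\le 2$ and $x=x_{\rm c}(n)$. If $y\ge\ys$, then $B_T(y)=\infty$
for all $T\ge2$. If $y<\ys$, then $B_T(y)<\infty$ for all large $T$. Hence
$y_T\to\ys$.
\end{Theorem}

The proof for $n=0$ does not extend, for two reasons. The coefficient of
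arches in the identity of~\cite{BBDDG} is no longer positive when $n\ge1$.
Also, the loops feel the surface just as much as a marked path does. In
Section~\ref{sec:identity} we therefore derive an identity for
configurations with \emph{two} paths. It shows that, for $y>\ys$, a path
which comes from far away on the left and ends on the surface takes its last
step towards the left with probability at most
\[
\frac{\ys-1}{2(y-1)}<\frac12 .
\]
So the last step retains information about the behaviour at infinity.
Section~\ref{sec:confined} develops crossing estimates near the surface. In
Section~\ref{sec:proof} we use them to show that this memory forces
adsorption, and that a second form of the identity rules out adsorption for
$y\le\ys$. Both steps need to know that two surface phases cannot coexist
(Theorem~\ref{thm:coex}). This is proved in the appendix, by an
energy--entropy argument in the spirit of Thouless~\cite{Th} and Simon and
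Sokal~\cite{SS}, with the energy bound supplied by the observable.

We end this introduction with the limits of these results.
Conjecture~\ref{conj} is not proved here for any $n<1$. For $1\le n\le2$ we
identify the transition through the order parameter $\theta$ and through
strips. We do not prove that the surface free energy is singular at $\ys$,
nor that the conclusion of (iii) fails for $y<\ys$.

\section{A three-leg identity in the presence of a boundary}
\label{sec:identity}

Throughout the paper $1\le n\le 2$, and $\phi\in[\pi/6,\pi/4]$ is defined by
$n=-2\cos4\phi$. We write
\[
x=x_{\rm c}(n)=\frac1{2\cos\phi},\qquad \alpha=\cos3\phi\le0,\qquad
\eps=\cos2\phi\ge0,\qquad \beta(y)=\frac{1-(y-1)\eps}{y}.
\]
Then $\ys=1+1/\eps$, and $\beta(y)$ has the sign of $\ys-y$.

It is convenient to draw the dual triangular lattice. Its vertices are
called \emph{sites}, and \emph{row} $k$ is the set
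$\frac12+\mathbb Z+ke^{i\pi/3}$. Honeycomb vertices become triangles, and
honeycomb mid-edges become edges. A \emph{domain} is a convex polygon made
of triangles. Its \emph{surface triangles}, of weight $xy$, are those with
an edge in row $0$; the others have weight $x$. In an \emph{unweighted}
domain all triangles have weight $x$. For a set $S$ of boundary edges,
called \emph{legs}, $Z^S$ denotes the total weight of the configurations of
disjoint loops and paths in which the paths pair up the legs. We write
$Z=Z^\emptyset$.

Directions are measured counterclockwise from the upward vertical. Let
$\nu(b)$ be the direction of the inward normal at a boundary edge $b$.
Follow the direction of a path continuously, starting from $\nu(b)$ at $b$.
If the path ends at a boundary edge $b'$, its final direction is
\begin{equation}\label{eq:final}
\nu(b')-\pi,
\end{equation}
where $\nu$ is continued counterclockwise along the boundary from $b$ to
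$b'$.

Fix one leg $b_1$, or three legs $b_1,b_2,b_3$ in counterclockwise order,
none of them on a surface triangle. Continue $\nu$ counterclockwise from
$b_1$, and fix complex numbers $c_j$. For an edge $p$ together with a
direction of crossing, define
\[
F(p)=\sum_j c_j\sum_{\gamma:\,b_j\leadsto p}
x^{|\gamma|}y^{c(\gamma)}n^{\ell(\gamma)}\,e^{3i\phi\,\vartheta/\pi}.
\]
Here $\gamma$ contains a \emph{free path}, possibly empty, from $b_j$ to
$p$. It arrives in the given direction, and $\vartheta$ is $\nu(b_j)$ plus
its winding. If there are three legs, $\gamma$ also contains a path joining
the other two.

With one leg, $F$ is Smirnov's observable~\cite{Smirnov} written as a
current, and the next lemma is the local identity of~\cite{BBDDG}. The new
case is that of three legs. A similar cancellation appears for percolation
in~\cite{KS}, and related conserved currents are constructed algebraically
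in~\cite{IWWZ}.

\begin{Lemma}[\textbf{The local identity}]\label{lem:local}
If there are three legs, assume that
\begin{equation}\label{eq:c}
c_1+c_2e^{2i\phi}+c_3e^{4i\phi}=0 .
\end{equation}
Then the total current $F$ entering a triangle of weight $x$ equals the
total current leaving it. For a surface triangle, the net current entering
through its two slanted edges is
\begin{equation}\label{eq:surf}
\frac{1-(y-1)e^{2i\phi}}y\,F_{\rm left}
+\frac{1-(y-1)e^{-2i\phi}}y\,F_{\rm right}.
\end{equation}
Here $F_{\rm left}$ and $F_{\rm right}$ are the contributions to the current
leaving through its bottom edge from paths which enter it on the left and on
the right.
\end{Lemma}

\begin{proof}
Let $t$ have weight $x$. We sort the configurations whose free path points
into $t$ according to the state of $t$.

If $t$ is not visited, the free path can be extended by a left or a right
turn. Each configuration whose free path points out of $t$ arises exactly
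once in this way. These terms balance, since $x(e^{i\phi}+e^{-i\phi})=1$.

If $t$ lies on a loop, the free path can be continued around this loop in
either direction, until it points into $t$ again. This gives two
configurations with the same triangles and one loop fewer. Each
configuration in which $t$ lies on the free path arises exactly once in this
way. The free path starts on the boundary, so it reaches the loop from
outside, and $\vartheta$ changes by $\pm4\pi/3$. The three terms cancel,
since $n+2\cos4\phi=0$.

Finally, $t$ may lie on the other path. Then the two paths form three
branches joining the legs to $t$, and any one of them can be taken as the
free path. The three resulting configurations have the same weight. Let
$\vartheta_j$ be the final direction of the $j$th branch. For $j=1,2$,
follow branch $j$, turn right at $t$, and follow branch $j+1$ backwards.
By~\eqref{eq:final},
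\[
\vartheta_j-\pi/3-\big(\vartheta_{j+1}-\nu(b_{j+1})\big)=\nu(b_{j+1})-\pi .
\]
Thus $\vartheta_{j+1}=\vartheta_j+2\pi/3$, and the three terms cancel
by~\eqref{eq:c}.

At a surface triangle only the first case can occur. A contribution $f$
entering on the left produces $xye^{i\phi}f$ leaving on the right, and
$xye^{-i\phi}f$ leaving at the bottom. Since $e^{i\phi}=x(1+e^{2i\phi})$,
\[
\frac{1-xye^{i\phi}}{xye^{-i\phi}}=\frac{1-(y-1)e^{2i\phi}}{y}.
\]
Contributions entering on the right give the conjugate factor.
\end{proof}

For $T\ge2$ and $L\ge 6T$, take the trapezoid between rows $0$ and $T$ with
base of length $L$ and base angles $\pi/3$. Remove the triangle at each of
its two bottom \emph{corners}, and call the result $D_{T,L}$. The two new
boundary edges are labelled $1$ (on the left) and $2$ (on the right). The
rest of the boundary consists of the base, the two slanted \emph{sides} and
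the top. Let $a$ be a middle edge of the top. Sums over the top always omit
$a$.

For $b$ on the top or on a side, write $Z^{12ab}=X(b)+Y(b)$, where $X(b)$
counts the configurations in which $a$ is joined to $b$. Let
$X_\tp,X_\sd,Y_\tp,Y_\sd$ be the corresponding sums over $b$.

For $v$ on the base, a configuration counted by $Z^{12av}$ contains a path
from $1$ or $2$ to $v$. We call it \emph{forward} if this path comes from
$1$ and enters its last triangle on the left, or comes from $2$ and enters
it on the right. Otherwise we call it \emph{backward}. This splits
\[
U:=\sum_{v}Z^{12av}=\Uf+\Ub .
\]

\begin{Proposition}\label{prop:global}
In $D_{T,L}$ we have
\begin{equation}\label{eq:one}
Z=\alpha\sum_{\tp}Z^{ab}+\eps\sum_{\sd}Z^{ab}+\cos\phi\,(Z^{1a}+Z^{2a})
+\beta(y)\sum_vZ^{av}.
\end{equation}
Moreover, for every real $\psi$,
\begin{multline}\label{eq:three}
2\cos\psi\,\big(Z^{12}-\alpha X_\tp-\eps X_\sd\big)
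+\beta^{\rm f}\Uf+\beta^{\rm b}\Ub\\
=\cos\psi\,(Z^{1a}+Z^{2a})-\cos(\psi+\phi)\,Y_\tp-\cos(\psi+2\phi)\,Y_\sd,
\end{multline}
where
\[
y\beta^{\rm f}=\cos(\psi-2\phi)-(y-1)\cos\psi,\qquad
y\beta^{\rm b}=\cos(\psi-2\phi)-(y-1)\cos(\psi-4\phi).
\]
\end{Proposition}

\begin{proof}
Sum Lemma~\ref{lem:local} over all triangles. The current entering at the
legs, which comes from empty free paths, equals the current leaving through
the other boundary edges off the base, plus the terms~\eqref{eq:surf}.

With the single leg $a$ and $c_1=e^{-3i\phi}$, the real part of this
relation is~\eqref{eq:one}.

Now take the legs $1,2,a$, for which $\nu=-\pi/3,\pi/3,\pi$, and
\[
c_1=e^{i(\psi+\phi)},\qquad c_2=e^{-i(\psi+\phi)},\qquad
c_3=-2\cos\psi\;e^{-3i\phi}.
\]
Then~\eqref{eq:c} holds. The entering current is
$e^{i\psi}Z^{2a}+e^{-i\psi}Z^{1a}-2\cos\psi\,Z^{12}$. By~\eqref{eq:final},
the factor $c_je^{3i\phi\vartheta/\pi}$ carried by a free path ending on the
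boundary is as follows.
\[
\begin{array}{c|ccc}
 &\text{top, left of }a&\text{left side}&\text{base}\\ \hline
\text{from }1&e^{i(\psi+\phi)}&e^{i(\psi+2\phi)}&e^{i(\psi-2\phi)}\\
\text{from }a&-2\cos\psi\;e^{-3i\phi}&-2\cos\psi\;e^{-2i\phi}&\text{impossible}
\end{array}
\]
The mirror images of these cases carry the conjugate factors, and planarity
excludes all other cases. Taking real parts gives~\eqref{eq:three}.
\end{proof}

Identity~\eqref{eq:one} is the one in~\cite{BBDDG}, with the corners
removed. We also need its unweighted forms. In an unweighted domain, set
$G(a,b)=Z^{ab}/Z$. In a full trapezoid with $a$ on the top, let $A,E,B$ be
the sums of $G(a,b)$ over the top, the sides and the base. Then
\begin{equation}\label{eq:pure}
\alpha A+\eps E+B=1 .
\end{equation}
In an equilateral triangle, the side containing $a$ has coefficient
$\alpha\le0$ and the other two sides have coefficient $\cos\phi$. Hence
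\begin{equation}\label{eq:triangle}
\sum_{b\text{ on the other two sides}}G(a,b)\ge1 .
\end{equation}

\section{Confined loops}\label{sec:confined}

From now on $c$ and $C$ denote positive constants which may depend on $n$
and $y$. We omit integer parts, and all length scales are understood to be
large.

\subsection{The spin representation}\label{sec:spins}

Following~\cite{DGPS}, we view loops and paths as the interfaces of a spin
configuration $\sigma$, which gives a sign $s\in\{+,-\}$ to each site of the
domain. Let
\[
w(\sigma)=n^{k(\sigma)}x^{e(\sigma)}\prod_uh_u(\sigma_u),
\]
where $k$ is the number of clusters of either sign, $e$ is the number of
edges whose ends disagree, and the \emph{fields} $h_u$ are positive. Fix
boundary spins which change sign at a set $S$ of $2m$ edges. For each
surface triangle whose two bottom sites have the sign $s$, give its apex a
factor $y$ when it has the sign $-s$. There are no other fields. Then the
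total weight is $n^{m+1}x^mZ^S$, up to a factor $y$ for each leg on the
base.

The weight $w$ is log-supermodular in all the spins, including those on the
boundary~\cite{DGPS}. We recall why, since we need a slight variant. Let
$d_s$ be the dimension of the cycle space of the graph induced by the spins
$s$. Then $k=d_++d_-+e+\text{const}$, and $d_+$ and $d_-$ are supermodular.
The mixed second difference of $e$ at two sites is $-2$ if they are adjacent
and $0$ otherwise. Adjacent sites have a common neighbour, so their mixed
second difference of $d_++d_-$ is at least $1$. Log-supermodularity follows,
because $n\ge1$ and $nx^2\le1$.

We use the standard consequences freely (see~\cite{AD}
and~\cite[Chap.~2]{Grimmett}). Marginals of $w$ are log-supermodular. Given
the spins on any set, increasing events are positively correlated (FKG).
Freezing more spins to $+$, or raising frozen spins while keeping the
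fields, increases the law of the others. It also increases the \emph{odds}
that a given set is all $+$ rather than all $-$. Finally, flipping one spin
changes $w$ by a bounded factor (\emph{finite energy}).

For a set $V$ of sites, let $\partial V$ be the set of sites outside $V$ and
adjacent to it. Given spins on $\partial V$, the \emph{wired law} $W_V$ is
obtained by replacing $k$ with the number $k_V$ of clusters that do not meet
$\partial V$. This amounts to joining all of $\partial V$ to two extra
frozen sites, one of each sign. The above argument still applies, so $W_V$
satisfies FKG and is increasing in the spins of $\partial V$.

The next lemmas also hold with the signs exchanged.

\begin{Lemma}\label{lem:markov}
Condition on the spins outside $V$.
\begin{itemize}
\item[(i)] Suppose that for each component $V'$ of $V$, the sites of
$\partial V'$ of each sign lie in one cluster of the configuration outside
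$V$. Then the law in $V$ is $W_V$.
\item[(ii)] If $\Gamma$ is a connected set of $+$ spins outside $V$,
possibly empty, then the law in $V$ dominates the wired law $W_V^\Gamma$
with $+$ on $\partial V\cap\Gamma$ and $-$ on $\partial V\setminus\Gamma$.
\end{itemize}
\end{Lemma}

\begin{proof}
In case (i), $k-k_V$ is constant. For (ii), first lower all spins outside
$V\cup\Gamma$ to $-$. Up to a constant, $k-k_V$ is then the number of $-$
clusters not contained in $V$. This is an increasing function of the spins
in $V$, and FKG applies.
\end{proof}

The deep input from~\cite{DGPS} is their Theorem~1: \emph{for $n\in[1,2]$
and $x=x_{\rm c}(n)$ there is $c>0$ such that, for all $k>1$ and all
boundary conditions, the annulus between the lattice balls of radii $k$ and
$2k$ contains a loop surrounding its centre with probability at least $c$.}
Such a loop is bordered by a circuit of each sign.

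An \emph{$s$-fence of width $r$} along a plane curve is a connected set of
spins $s$ with three properties. It lies within distance $r$ of the curve.
It comes within distance $r$ of every point of the curve. It meets every
path of sites going from distance at most $r/20$ to distance more than $r$
from the curve.

\begin{Lemma}\label{lem:fence}
Let $N$ be the set of lattice sites within distance $2r$ of a curve of
length at most $Kr$. Let $\Gamma$ be a connected set of sites, possibly
empty. Let $V\subset N\setminus\Gamma$ consist of interior sites without
field, with $\partial V\cap N\subset\Gamma$. Condition on any spins outside
$V$ that are $+$ on $\Gamma$. With probability at least $c(K)>0$, the spins
of $V$, completed by $+$ on $N\setminus V$, contain a $+$-fence of width $r$
along the curve.
\end{Lemma}

\begin{proof}
Consider first $W_{N\cup\Gamma}$ in the plane, with boundary spins $-$ and
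no field. Choose points spaced $r/20$ apart along the curve. By the quoted
theorem and monotonicity, each of them has, with probability at least $c$, a
$+$ circuit within distance $r$ that surrounds its disc of radius $r/10$. By
FKG all these circuits exist with probability at least $c(K)$, and then the
outermost ones form a fence. Conditioning $\Gamma$ to be $+$ increases this
probability, and gives the law $W_V^\Gamma$ in $V$. Now apply
Lemma~\ref{lem:markov}(ii).
\end{proof}

The following reflection argument is classical for the Ising model;
compare~\cite{GH,MMS}.

\begin{Lemma}\label{lem:reflect}
Let $\rho$ be a lattice reflection that preserves $V$ and the set of edges
incident to $V$, with $h_{\rho u}(s)=h_u(-s)$ in $V$. Condition on the spins
outside $V$. Suppose that they contain a connected set $\Gamma$ of $+$ spins
with $\partial V\subset\Gamma\cup\rho\Gamma$. Then any set
$I=\rho I\subset V$ is at least as likely to be all $+$ as to be all $-$.
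\end{Lemma}

\begin{proof}
The law in $V$ dominates $W=W_V^\Gamma$. Reflecting and flipping all spins
turns $W$ into the wired law $W'$ whose $+$ boundary sites form the set
$\partial V\setminus\rho\Gamma\subset\Gamma$. So $W$ dominates $W'$, and
$W(I\equiv+)\ge W'(I\equiv+)=W(I\equiv-)$.
\end{proof}

\begin{Corollary}\label{cor:trap}
Let $\Omega$ be the unweighted trapezoid formed by the part of $D_{T,6T}$
between rows $1$ and $T$. In $\Omega$ we have $|\alpha|A\le2B$, and
$G(a,b)\le B/T$ for every edge $b$ on a side.
\end{Corollary}

\begin{proof}
We claim that $G(a,b)\le G(a,\rho b)$ in two cases. In the first, $b$ is on
the left side and $\rho$ is the reflection in the bisector of the bottom
left angle. In the second, $b$ is on the base, within distance $2T$ of that
angle, and $\rho$ is the reflection in the vertical line through the right
end of $b$.

In both cases, the axis separates $b$ from $a$, and the part of $\Omega$ on
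the same side as $b$ reflects into $\Omega$. Let $I$ be the arc of boundary
sites between $b$ and $\rho b$. Let $V$ consist of $I$, the interior sites
of $\Omega$ in that part (axis included), and their mirror images. Give the
sign $+$ to the boundary arc $\Gamma$ from $b$ to $a$ that avoids $I$, and
the sign $-$ to the arc from $a$ to $\rho b$ that avoids $I$. The odds for
$I$ to be $+$ are $G(a,\rho b)/G(a,b)$. So the claim follows from
Lemma~\ref{lem:reflect}.

The same holds on the right. The first case gives $E\le B$, and
then~\eqref{eq:pure} gives $|\alpha|A\le2B$. The two cases together show
that, for $b$ on a side, $G(a,b)\le G(a,v)$ for at least $T$ edges $v$ of
the base.
\end{proof}

\subsection{Loops in a half-plane}\label{sec:hp}

For real $u$, let $H_R(u)$ be the set of sites in rows $\ge1$ within
distance $R$ of $u$, and let $H_R=H_R(0)$. Let $\mu_R^s$ be the law in $H_R$
when row $0$ is $+$ and all other sites outside $H_R$ have the sign $s$.
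Each $-$ spin in row $1$ carries a factor $y$. These are the two measures of
Theorem~\ref{thm:main}. By Lemma~\ref{lem:markov} and monotonicity, in any
half-disc of interior sites that rests on $+$ spins of row $0$,
\begin{equation}\label{eq:sandwich}
\mu_R^-\ \le\ \text{the law given any spins outside}\ \le\ \mu_R^+ .
\end{equation}

An \emph{$s$-finger} is a path of spins $s$, in rows $\ge1$, that starts in
row $1$. An \emph{$s$-arch} in a half-annulus $H_R\setminus H_r$ is a path
of spins $s$ in this set, from row $1$ on the left to row $1$ on the right.
The outermost $s$-arch is determined by the spins on it and outside it.
Given these spins, the law inside is $\mu_R^s$ with further spins frozen to
$s$. It therefore favours $s$ at least as much as $\mu^s_R$ does.

We measure the ability of each sign to leave the surface, against hostile
boundary conditions, by
\[
p_s(R)=\mu_{4R}^{-s}\big(\text{some $s$-finger reaches row }R\big).
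\]

\begin{Lemma}\label{lem:extend}
{\rm(i)} For every $K\ge 1$,
\[
\mu_R^{-s}(\text{some $s$-finger has diameter}\ge R/K)\le C(K)\,p_s(R).
\]
{\rm(ii)} Given that row $0$ is $+$, and given any other spins outside
$H_{40R}\setminus H_{20R}$, this half-annulus contains an $s$-arch with
probability at least $c\,p_s(R)^2$.
\end{Lemma}

\begin{proof}
(i) Let $q$ be the left-hand side, and $m=R/(10K)$. We work under
$\mu_{4R}^{-s}$. By~\eqref{eq:sandwich}, $H_R$ contains such a finger with
probability at least $q$. We first show that, with probability at least
$c(K)q$, some $s$-finger reaches row $m$ inside $H_{2R}$.

Tile rows $1,\dots,m$ by lattice rhombi of side $m$. A finger as above which
stays below row $m$ crosses one of $O(K)$ rhombi between its slanted sides.
Fix such a rhombus $Q$, and let $\mathfrak A$ be the event that some
$s$-finger in $H_R$ crosses it. Condition on the lowest $s$-crossing
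$\Gamma$ of $Q$. Apply Lemma~\ref{lem:fence}, with width $m/10$, to the
slanted midline of $Q$ extended from row $-m$ to row $2m$. Take for $V$ the
part of $N$ above $\Gamma$, which avoids row $1$. Given all spins outside
$V$, with probability at least $c$ a path of spins $s$ joins $\Gamma$ to the
top of $Q$. Such a path meets every $s$-crossing of $Q$. By FKG for the
conditional law, this event and $\mathfrak A$ occur together with
probability at least $c\,\mu_{4R}^{-s}(\mathfrak A)$. This proves the first
step.

Now add a fence of width $m/10$ along the part of row $m$ in $H_{2R}$,
continued by a vertical segment up to height $2R$ above the origin. By FKG,
$p_s(R)\ge c(K)q$.

(ii) By~\eqref{eq:sandwich}, each of the half-discs $H_{4R}(\pm30R)$
contains an $s$-finger reaching row $R$ with probability at least $p_s(R)$.
Add a fence of width $R/10$ along their two segments of row $R$, joined by
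an arc of radius $30R$, and use FKG.
\end{proof}

The next result is a key point of the argument. If both $p_+$ and $p_-$
tended to $0$, the sign that prevails along the surface would be dictated by
distant boundary conditions.

\begin{Theorem}\label{thm:coex}
For every $y>0$, we have $\limsup_{R\to\infty}\big(p_+(R)+p_-(R)\big)>0$.
\end{Theorem}

The proof is in the appendix. We draw two consequences.

\begin{Corollary}\label{cor:limit}
The measures $\mu_R^+$ and $\mu_R^-$ have a common limit $\PR_y$. It is
invariant and ergodic under horizontal translation, and the probabilities of
local events are continuous in $y$. If $p_s(R)\not\to0$, then
$\PR_y$-almost surely every $H_r$ is surrounded by an $s$-arch.
\end{Corollary}

\begin{proof}
By~\eqref{eq:sandwich}, $\mu_R^+$ decreases and $\mu_R^-$ increases with
$R$. Take a sign with $p_s\not\to0$. Apply Lemma~\ref{lem:extend}(ii) in
many disjoint half-annuli. It shows that $H_{r'}\setminus H_r$ contains an
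$s$-arch with probability tending to $1$ as $r'\to\infty$, uniformly under
$\mu_R^\pm$ with $R\ge r'$. This gives the last assertion. Conditioning on
the outermost arch shows that the limit of $\mu_R^{-s}$ favours $s$ at least
as much as the limit of $\mu_R^s$ does. So the limits agree.

Invariance and mixing now follow from~\eqref{eq:sandwich}. The probability
of an increasing local event is both an increasing and a decreasing limit of
continuous functions of $y$, so it is continuous.
\end{proof}

Let $\mathfrak F^s_R$ be the event that $H_{20R}$ contains an $s$-finger of
diameter at least $R$. If it fails, $H_{20R}$ contains a $(-s)$-finger of
diameter at least $R$. To see this, go along row $1$ from $-10R$ to $10R$,
passing around each $s$-cluster of rows $\ge1$ met on the way.

\begin{Corollary}\label{cor:small}
If $p_s(R)\to0$, then $\liminf p_{-s}(R)>0$ and
\[
\mu_{40R}^{s}(\mathfrak F_R^s)\le C\,p_s(40R).
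\]
By~\eqref{eq:sandwich}, this bound holds for all boundary conditions outside
$H_{40R}$.
\end{Corollary}

\begin{proof}
Suppose that $p_{-s}(R)\ge q$. Given the spins in $H_{20R}$, the half-annulus
$H_{40R}\setminus H_{20R}$ contains a $(-s)$-arch with probability at least
$cq^2$. Conditioning on the outermost such arch and using
Lemma~\ref{lem:extend}(i), we get
\begin{equation}\label{eq:mix}
\mu^s_{40R}(\mathfrak F^s_R)\le Cq^{-2}\mu^{-s}_{40R}(\mathfrak F^s_R)
\le Cq^{-2}p_s(40R).
\end{equation}
If $R$ is large in terms of $q$, this is at most $1/2$. Then
$\mu^s_{R'}(\mathfrak F_R^{-s})\ge1/2$ for all $R'\ge40R$. By
Lemma~\ref{lem:extend}(i), $p_{-s}(R')\ge q_0$ for all $R'\in[40R,80R]$,
where $q_0>0$ depends neither on $q$ nor on $R$.

Theorem~\ref{thm:coex} provides some $q\le q_0$ and arbitrarily large $R$
with $p_{-s}(R)\ge q$. Iterating, $p_{-s}\ge q_0$ on all the intervals
$[40^kR,80^kR]$, $k\ge1$, and these cover a half-line. Now
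use~\eqref{eq:mix} with $q=q_0$.
\end{proof}

\subsection{Loops in a strip}\label{sec:strip}

Here $T$ is fixed, and $\asymp$ means equality up to factors that are
bounded, above and below, independently of $L$ and $v$. In $D_{T,L}$, define
\begin{equation}\label{eq:BT}
B_T(y)=\limsup_{L\to\infty}\ \sum_v Z^{av}/Z .
\end{equation}

\begin{Proposition}\label{prop:strip}
If $y\ge\ys$, then $B_T(y)=\infty$. Whenever $B_T(y)=\infty$, each of the
following is at most $C(T)\,U/L$: the quantities $Z^{1a}$, $Z^{2a}$,
$X_\sd$, $Y_\sd$, and the contribution to $U$ of the edges $v$ within
distance $2T$ of the corners.
\end{Proposition}

\begin{proof}
Consider a parallelogram of height $T$ and length $L$, with a weighted base,
constant spins on the base and constant spins on the top. Let $z_0(L)$ and
$z_1(L)$ be its total spin weight when these two signs are equal and
opposite, respectively. Cutting across the strip changes $k$ and $e$ by
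$O(T)$. Hence $z_i(L+L')\asymp z_i(L)z_i(L')$, and Fekete's lemma gives
$z_i(L)\asymp\Lambda_i^L$ for some $\Lambda_i>0$.

Let $d$ be the horizontal distance from $v$ to $a$. Cutting $D_{T,L}$ at
$a$, at $v$ and near its ends gives
\[
Z\asymp\Lambda_0^L,\quad
Z^{1a}\asymp Z^{2a}\asymp(\Lambda_0\Lambda_1)^{L/2},\quad
Z^{av}\asymp\Lambda_0^{L-d}\Lambda_1^{d},\quad
Z^{12av}\asymp\Lambda_0^{d}\Lambda_1^{L-d}.
\]
Likewise $Z^{ab}\asymp Z^{12ab}\asymp(\Lambda_0\Lambda_1)^{L/2}$ for $b$ on
a side. In particular, $B_T(y)=\infty$ if and only if
$\Lambda_1\ge\Lambda_0$.

If $y\ge\ys$, then $\alpha\le0$ and $\beta(y)\le0$, so~\eqref{eq:one} gives
$\Lambda_0^L\le C(T)(\Lambda_0\Lambda_1)^{L/2}$. Thus
$\Lambda_1\ge\Lambda_0$.

If $\Lambda_1\ge\Lambda_0$, then every term of $U$ is at least
$c(T)(\Lambda_0\Lambda_1)^{L/2}$, since $d\le L/2$. The listed quantities
are all at most $C(T)(\Lambda_0\Lambda_1)^{L/2}$.
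\end{proof}

\section{The critical surface fugacity is $1+2/\sqrt{2-n}$}\label{sec:proof}

\subsection{Loss of memory at the surface}\label{sec:memory}

Let $P^v$ be the probability measure on the configurations counted by
$Z^{12av}$. We call a sequence $(R_k)$ \emph{lacunary} if
$R_{k+1}\ge2R_k$ for all $k$.

\begin{Proposition}\label{prop:memory}
Suppose that $\sum_kp_+(R_k)=\infty$ for some lacunary sequence. Then
$P^v(\text{backward})\to1/2$ as $T\to\infty$, uniformly in $L$ and in the
edges $v$ at distance at least $2T$ from the corners.
\end{Proposition}

\begin{proof}
Put the origin at the midpoint of $v$, and let $o$ be the site of row $1$
above it. Choose the boundary spins to be $+$ on the right part of the base
and $-$ on its left part. The boundary arc from $a$ to $1$ is then $+$. Near
the origin, the boundary spins and the fields are preserved by the
reflection $\rho$ in the vertical axis combined with a spin flip.

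Let $\tau=+$ if a path of $+$ spins joins the right part of the base to the
arc from $a$ to $1$, and $\tau=-$ otherwise. Then $\tau=+$ exactly when $v$
is joined to the leg $1$. A configuration is forward if and only if
$\sigma_o=\tau$. It is therefore enough to prove two statements.
\begin{itemize}
\item[(a)] For every $\delta>0$ there is $r$ such that, given any spins
outside $H_r$, each value of $\sigma_o$ has probability at least
$1/2-\delta$.
\item[(b)] For fixed $r$, with probability tending to $1$ as $T\to\infty$,
the spins outside $H_r$ determine $\tau$.
\end{itemize}
We write $\cA_k=H_{40R_k}\setminus H_{20R_k}$. These half-annuli are
disjoint.

\smallskip\noindent\emph{Proof of} (a).
A \emph{quarter-arch} is a path of $+$ spins in
$\{u\in H_r:\operatorname{Re}u\ge0\}\setminus\{o\}$ that goes from row $1$
to the set $\{0\le\operatorname{Re}u\le1/2\}$. Given the spins outside
$\cA_k$, this half-annulus contains a quarter-arch with probability at least
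$c\,p_+(R_k)$. Indeed, we can combine one finger and one fence as in
Lemma~\ref{lem:extend}(ii). As the series diverges, for large $r$ there is a
quarter-arch with conditional probability at least $1-\delta$.

Let $\Gamma$ be the outermost one, and let $V$ be the set of sites enclosed
by $\Gamma\cup\rho\Gamma$ and row $0$. The choice of $\Gamma$ does not
depend on the spins in $V$. The union of $\Gamma$ and the right part of the
base is a connected set of $+$ spins. By Lemma~\ref{lem:reflect} with
$I=\{o\}$, we have $\sigma_o=+$ with conditional probability at least $1/2$.
The bound for $\sigma_o=-$ follows by symmetry.

\smallskip\noindent\emph{Proof of} (b).
A \emph{barrier} in $\cA_k$ is a path from row $1$ on the right to row $1$
on the left, consisting of $+$ spins followed by $-$ spins. Either part may
be empty. A path of $+$ spins can enter or leave the region under a barrier
only through its $+$ part or through the right part of the base, and these
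are connected to each other. So if a barrier surrounds $H_r$, the spins in
$H_r$ do not affect $\tau$. It remains to show that, given the spins outside
$\cA_k$, this half-annulus contains a barrier with probability at least
$c\,p_+(R)$, where $R=R_k$.

Explore the union $\cC$ of the paths of $-$ spins in $\cA_k$ that start in
row $1$ on the left. If $\cC$ reaches row $1$ on the right, there is a
barrier. Otherwise, a path $\Gamma$ of $+$ spins crosses $\cA_k$ from its
inner to its outer boundary, and each site of $\Gamma$ is adjacent to $\cC$
or lies in row $1$ on the left. The part $V$ of $\cA_k$ to the right of
$\Gamma$ is unexplored. A barrier exists as soon as $\Gamma$ is joined to
row $1$ on the right by $+$ spins in $\cA_k$. We may thus assume that
$\Gamma$ does not meet row $1$ on the right.

Complete the spins of $V$ by $+$ outside $V$, and consider two increasing
events. The first is that $H_{4R}(30R)$ contains a $+$-finger reaching row
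$R$. To bound its probability, lower to $-$ all spins outside $\cA_k$ except
the right part of the base, and let $\lambda$ be the resulting law in
$\cA_k$. The $-$ spins on the inner and outer sides of $\cA_k$ are connected
through the left part of the base. Hence, given $\Gamma\equiv+$, the spins
to the left of $\Gamma$ have no influence on the law in $V$. So the true
conditional law in $V$ dominates the marginal of
$\lambda(\,\cdot\mid\Gamma\equiv+)$, and hence that of $\lambda$.
By~\eqref{eq:sandwich}, the first event has probability at least $p_+(R)$.

The second event is that there is a $+$-fence of width $R/10$ along the
segment of row $R$ in $H_{4R}(30R)$, continued counterclockwise along the
circle of radius $30R$ as far as the point $30Re^{7\pi i/6}$. Near this
curve, $V$ contains no site of row $1$. By Lemma~\ref{lem:fence}, applied to
$\Gamma$ and $V\cap N$, this event has probability at least $c$.

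By FKG, both events occur with probability at least $c\,p_+(R)$. They give a
path of $+$ spins which starts in row $1$ on the right, and which can only
leave $V$ through $\Gamma$. This produces a barrier.
\end{proof}

Combined with Proposition~\ref{prop:strip}, this gives the following.

\begin{Corollary}\label{cor:half}
Suppose that $\sum_kp_+(R_k)=\infty$ for some lacunary sequence, and let
$\delta>0$. If $T$ is large enough and $B_T(y)=\infty$, then
$|\Ub/U-1/2|\le\delta$ for all large $L$.
\end{Corollary}

\subsection{Adsorption above $\ys$}\label{sec:above}

Let $n<2$ and $y>\ys$. At $\psi=\pi/2$, identity~\eqref{eq:three} reduces to
\begin{equation}\label{eq:key}
\sin2\phi\;U-(y-1)\sin4\phi\;\Ub
=y\,\big(\sin\phi\;Y_\tp+\sin2\phi\;Y_\sd\big).
\end{equation}
The right-hand side is non-negative. Hence, for all $T$ and $L$,
\begin{equation}\label{eq:back}
\frac{\Ub}U\le\frac{\ys-1}{2(y-1)}<\frac12 .
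\end{equation}
We know that $B_T(y)=\infty$. Corollary~\ref{cor:half} thus shows that
$\sum_kp_+(R_k)<\infty$ for every lacunary sequence. In particular
$p_+(R)\to0$, and Corollary~\ref{cor:small} gives
\[
\sum_k\PR_y\big(\mathfrak F^+_{2^k}\big)<\infty .
\]
Choose $k_0$ so that, with positive probability, none of these events occurs
for $k\ge k_0$. By FKG, the probability stays positive if we also require
all spins in $H_{2^{k_0}}$ to be $-$.

On this event there is no $+$-arch around the site $o$ above the origin.
Indeed, such an arch would have diameter in $[2^k,2^{k+1})$ for some
$k\ge k_0$, and $\mathfrak F^+_{2^k}$ would occur. So the $-$ cluster of $o$
is infinite. The interface between this cluster and row $0$ is then an
infinite path through the surface triangle below $o$. Conversely, an
infinite path through this triangle borders an infinite $-$ cluster of $o$.
Thus the probability that a given surface triangle lies on an infinite path
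is
\[
\theta(y)=\PR_y(o\text{ lies in an infinite $-$ cluster})>0 .
\]
By ergodicity, the surface triangles on infinite paths have density
$\theta(y)$.

Finally, $p_-\not\to0$, so there are arbitrarily large $-$-arches. An
interface can leave the region under such an arch only through the two
surface triangles below its ends. Infinite paths are infinite in both
directions, so each of them uses both triangles for every large arch. Hence
there is only one. This proves Theorem~\ref{thm:main}(ii).

\subsection{Comparison with an unweighted surface}\label{sec:compare}

We now work in $D_{T,6T}$. The quantities $G,A,E,B$ refer to the unweighted
trapezoid $\Omega$ of Corollary~\ref{cor:trap}.

Fix a sign $s$, and an edge $b$ on the top or on a side. Let $I_b$ be the
arc of boundary sites between $a$ and $b$ that avoids the base. Give the
sign $+$ to the base, $s$ to $I_b$, and $-s$ to the other boundary sites.
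Let $\pi(b)$ be the probability that an $s$-finger reaches $I_b$, and set
\[
N(b)=Z^{12ab}/Z^{12}\quad\text{if }s=+,\qquad
N(b)=Z^{ab}/Z\quad\text{if }s=-.
\]
If $I_b$ is left free, the odds for it to be all $s$ rather than all $-s$
are $nxN(b)$. When $s=+$, we have $Y(b)=\pi(b)N(b)Z^{12}$. We claim that
\begin{equation}\label{eq:NG}
(1-\pi(b))\,N(b)\le G(a,b)\le N(b).
\end{equation}
Freezing row $1$ to $-s$ lowers the odds to $nxG(a,b)$, which proves the
second inequality. For the first, fix the union $\cC$ of all $s$-fingers,
and suppose that it neither meets $I_b$ nor is adjacent to it. By
Lemma~\ref{lem:markov}(i), the odds given $\cC$ are the same as if row $1$,
$\cC$ and the neighbours of $\cC$ were all frozen to $-s$. They are thus at
most $nxG(a,b)$. Summing over $\cC$ proves the claim.

\begin{Proposition}\label{prop:error}
Suppose that $p_s(R)\to0$, and let $b_1,b_2$ be the lowest edges of the two
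sides. Then, as $T\to\infty$,
\[
\mathcal R:=|\alpha|\sum_\tp\pi(b)N(b)+\sum_\sd\pi(b)N(b)+N(b_1)+N(b_2)=o(B).
\]
\end{Proposition}

\begin{proof}
Let $j=j(b)$ be the lowest row touched by $b$. We show that
\begin{equation}\label{eq:pi}
1-\pi(b)\ge c\sqrt{j/T},\qquad\text{and}\qquad
\max_{j(b)\ge\delta T}\pi(b)\to0\quad\text{for every }\delta>0 .
\end{equation}
We use two kinds of events, both of which favour the sign $-s$.

For a power of two $r\le3T$, let $\mathfrak E_r$ be the event that every
$s$-finger starting at a distance in $[r,2r]$ from the nearer corner has
diameter less than $r/100$. Such fingers reach neither the sides nor the
top. Cover their starting points by a bounded number of half-discs and apply
Corollary~\ref{cor:small} with $R=r/1000$. This shows that the probability
of $\mathfrak E_r$ tends to $1$ as $r\to\infty$, uniformly in $T$ and $b$.

Next, let $R\le j/100$, and consider the sector between the distances $20R$
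and $40R$ from a corner. A \emph{shield} is a path of spins $-s$ in this
sector from row $1$ to the side. Given the spins outside the sector, there
is a shield with probability at least $c$. Indeed, $\liminf p_{-s}>0$ by
Corollary~\ref{cor:small}, so we can combine a finger with a fence as
before. In Lemma~\ref{lem:fence} we take for $\Gamma$ the part of the side
in the sector, which has the sign $-s$. A shield keeps away from $I_b$ all
$s$-fingers that start within distance $20R$ of its corner.

For the first bound in~\eqref{eq:pi}, require a shield with $R=j/100$ at
each corner, and all the events $\mathfrak E_r$ with $r\ge10R$. If $j$ is
large, each $\mathfrak E_r$ has probability at least $2^{-1/2}$, and there
are $\log_2(T/j)+O(1)$ of them. So FKG gives the bound. If $j$ is bounded,
replace the shields by fixing a bounded number of interior spins near the
corners to $-s$. For the second statement, try $m$ disjoint sectors at each
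corner, with $R=2^{-i}\delta T/100$ and $0\le i<m$. A number of events
$\mathfrak E_r$ that is bounded in terms of $m$ and $\delta$ deals with the
remaining fingers. Thus $\pi(b)\le2(1-c)^m+o(1)$, and $m$ is arbitrary.

By~\eqref{eq:NG}, $N(b)\le G(a,b)/(1-\pi(b))$. Now
Corollary~\ref{cor:trap} and~\eqref{eq:pi} give
\[
\mathcal R\le o(B)+C\,\frac BT\sum_{j\le\delta T}\sqrt{T/j}
\le\big(o(1)+C\sqrt\delta\big)B .
\]
Since $\delta$ is arbitrary, the proposition follows.
\end{proof}

\subsection{No adsorption up to $\ys$}\label{sec:below}

Let $y\le\ys$, and suppose for a contradiction that $p_+(R)\to0$. We choose
$\psi$ such that
\[
\cos\psi>0,\qquad \beta^{\rm f},\beta^{\rm b}\ge0,\qquad
|\cos(\psi+\phi)|\le C|\alpha| .
\]
If $n<2$, take $\psi=2\phi$. Then $\beta^{\rm f}=\beta^{\rm b}=\beta(y)$ and
$\cos(\psi+\phi)=\alpha$. If $n=2$, take $\psi$ slightly below $\pi/2$. This
works because $\alpha\ne0$, and $\beta^{\rm f}=\beta^{\rm b}=1/y$ at
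$\psi=\pi/2$.

We apply Section~\ref{sec:compare} with $s=+$. By~\eqref{eq:NG},
$X_\sd\le EZ^{12}$ and $X_\tp\ge AZ^{12}-Y_\tp$. Since $\alpha\le0\le\eps$,
identity~\eqref{eq:pure} gives
\begin{equation}\label{eq:lower}
Z^{12}-\alpha X_\tp-\eps X_\sd\ \ge\ BZ^{12}-|\alpha|Y_\tp
\ \ge\ (B-\mathcal R)Z^{12}.
\end{equation}
By finite energy, $Z^{1a}+Z^{2a}\le C(N(b_1)+N(b_2))Z^{12}$. So the
right-hand side of~\eqref{eq:three} is at most $C\mathcal RZ^{12}$. It
follows that $B\le C\mathcal R$, which contradicts
Proposition~\ref{prop:error}.

Hence $p_+\not\to0$ for all $y\le\ys$. By Corollary~\ref{cor:limit}, there
are almost surely arbitrarily large $+$-arches. No interface can leave the
region under such an arch. This proves Theorem~\ref{thm:main}(i).

The function $\theta$ is a decreasing limit of probabilities of local
events, so it is upper semi-continuous. As $\theta(\ys)=0$, it tends to $0$
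as $y\downarrow\ys$.

\subsection{The special point}

Let $n<2$ and $y=\ys$, and suppose that $p_-(R)\to0$. We apply
Section~\ref{sec:compare} with $s=-$. Divide~\eqref{eq:one} by $Z$, and use
$\beta(\ys)=0$, \eqref{eq:NG} and finite energy. This gives
\[
1\le\alpha A+\eps E+C\mathcal R=1-B+C\mathcal R,
\]
which again contradicts Proposition~\ref{prop:error}. So $p_-\not\to0$, and
there are almost surely arbitrarily large $-$-arches. Their clusters are
finite, because there are arbitrarily large $+$-arches too. The outer
boundary of such a cluster is a loop which visits the surface triangles
below both ends of the arch. This proves (iii), and completes the proof of
Theorem~\ref{thm:main}.\qed

\subsection{Convergence of $y_T$ to $\ys$}

The case $y\ge\ys$ of Theorem~\ref{thm:strip} is part of
Proposition~\ref{prop:strip}. Let $y<\ys$, and suppose that $B_T(y)=\infty$
for arbitrarily large $T$. Take $\psi=\pi/2-\phi$ in~\eqref{eq:three}. The
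term $Y_\tp$ disappears, and $2\cos\psi\,(Z^{12}-\alpha X_\tp)\ge0$. By
Proposition~\ref{prop:strip},
\[
\beta^{\rm f}\,\frac{\Uf}U+\beta^{\rm b}\,\frac{\Ub}U\le\frac{C(T)}L .
\]
We have shown that $p_+\not\to0$, so Corollary~\ref{cor:half} applies. Let
$L$ and then $T$ tend to infinity. We obtain
\[
0\ge\tfrac12(\beta^{\rm f}+\beta^{\rm b})=\sin3\phi\;\beta(y),
\]
which is false for $y<\ys$. This proves Theorem~\ref{thm:strip}.\qed

\medskip\noindent\textbf{Remark.}
For $1<n<2$ and $y>\ys$, the bound~\eqref{eq:back} is asymptotically an
equality. Indeed $p_+\to0$ and $\alpha\neq0$, so in $D_{T,6T}$ we have
$Y_\tp+Y_\sd=o(B)Z^{12}$. On the other hand, \eqref{eq:three} at
$\psi=2\phi$ and~\eqref{eq:lower} give
$|\beta(y)|\,U\ge(2\eps-o(1))BZ^{12}$. By~\eqref{eq:key},
\[
\frac{\Uf-\Ub}{U}\longrightarrow\frac{y-\ys}{y-1}\qquad(T\to\infty).
\]

\section*{Appendix. Proof of Theorem~\ref{thm:coex}}

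We argue by contradiction, and assume throughout that
\[
p_+(R)\to0\qquad\text{and}\qquad p_-(R)\to0 .
\]
From Section~\ref{sec:hp} we use only Lemma~\ref{lem:extend} and the
elementary facts about arches and fingers.

The assumption means that the surface has two stable phases. We first show
that they can be told apart by looking at a layer of bounded thickness. We
then consider a large triangle whose boundary changes phase at two points.
Different positions of these points give essentially disjoint events.
However, \eqref{eq:triangle} shows that their total weight is too large.

\begin{Lemma}\label{lem:shield}
For every $\delta>0$ there is $M\ge4$ with the following property. For every
$K$ and all $r$ large enough in terms of $K$ and $\delta$, if
$H_{Mr}(u)\subset H_R$ and $R\le Kr$, then for both signs
\[
\mu_R^s\big(H_{Mr}(u)\setminus H_r(u)\text{ contains an $s$-arch}\big)
\ge1-\delta .
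\]
\end{Lemma}

\begin{proof}
By Lemma~\ref{lem:extend}(i), with probability $1-o(1)$ all $(-s)$-fingers
have diameter less than $r/4$. Condition on their union $\cC$, and assume
that this is the case. Let $V$ be the set of sites of $H_R$ that are not in
row $1$, not in $\cC$ and not adjacent to $\cC$. If there is no $s$-arch, a
path of spins $-s$ crosses the half-annulus from inside to outside. It is
too long to meet $\cC$, so it lies in $V$.

By Lemma~\ref{lem:markov}(i), the law in $V$ is wired, with boundary spins
$s$ and no field. This is also the law in a large unweighted domain,
containing the whole disc of radius $2R$, given that all spins outside $V$
are $s$. Removing this conditioning makes the crossing more likely. Without
it, Lemma~\ref{lem:fence} shows that each of about $\log_2M$ disjoint annuli
around $u$ contains an $s$-fence along a circle with conditional probability
at least $c$. So the crossing has probability at most $CM^{-c}$, which is
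less than $\delta/2$ for large $M$.
\end{proof}

\begin{Lemma}\label{lem:detect}
For every $\delta\in(0,1/6)$ there is $t$ with the following property. For
every $K$, all large $r$ and every $u$, there is an increasing event
$\mathfrak D$, depending only on the spins of $H_r(u)$ in rows $1,\dots,t$,
such that
\[
\mu_R^+(\mathfrak D)\ge1-2\delta\quad\text{and}\quad
\mu_R^-(\mathfrak D)\le2\delta
\qquad\text{whenever }H_r(u)\subset H_R\text{ and }R\le Kr .
\]
\end{Lemma}

\begin{proof}
Take $M$ from Lemma~\ref{lem:shield} for the error $\delta/6$. Take $r_0$
large, and set $r_k=(4M)^kr_0$ and $t=2r_0$. Let $\mathfrak D_0(u)$ be the
event that $H_{r_0}(u)$ contains a $+$-finger of diameter at least $r_0/20$.
Let $\mathfrak D_{k+1}(u)$ be the event that at least two of
\[
\mathfrak D_k(u-3Mr_k),\qquad\mathfrak D_k(u),\qquad\mathfrak D_k(u+3Mr_k)
\]
occur. Then $\mathfrak D_k(u)$ is increasing, and depends only on the spins
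of $H_{r_k}(u)$ in rows $1,\dots,t$. We say that it \emph{shows} $+$ if it
occurs, and $-$ otherwise.

We claim that under $\mu^s_{Mr_k}$, centred at $u$, the event
$\mathfrak D_k(u)$ shows $s$ with probability at least $1-\delta$. For $k=0$
this follows from Lemma~\ref{lem:extend}(i), since an error requires a
$(-s)$-finger of diameter at least $r_0/20$.

Assume the claim for $k$, and work under $\mu^s_{Mr_{k+1}}$. By
Lemma~\ref{lem:shield} with $K=4M^2$, with probability at least $1-\delta/2$
each of the three half-discs of radius $r_k$ is surrounded by an $s$-arch
within radius $Mr_k$. Condition on the outermost such arches and on the
spins outside them. The three insides are independent, and each favours $s$
at least as much as $\mu^s_{Mr_k}$ does. So at least two of the three events
show $-s$ with probability at most $3\delta^2\le\delta/2$. This proves the
claim.

Finally, take the largest $k$ with $Mr_k\le r$, set
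$\mathfrak D=\mathfrak D_k(u)$, and use Lemma~\ref{lem:shield} once more.
\end{proof}

The next lemma says that exchanging halves of two configurations costs no
more than exchanging halves of the two constant ones.

\begin{Lemma}\label{lem:swap}
Let $f(\eta,\eta')>0$ be a log-supermodular function of the spins on two
disjoint sets, and let $\pm$ denote the constant configurations. Then for
all $\eta,\eta',\zeta,\zeta'$,
\[
\frac{f(\eta,\zeta')\,f(\zeta,\eta')}{f(\eta,\eta')\,f(\zeta,\zeta')}
\ \ge\ \frac{f(+,-)\,f(-,+)}{f(+,+)\,f(-,-)} .
\]
\end{Lemma}

\begin{proof}
Set
$g(\eta,\eta')=\log\frac{f(\eta,\eta')f(-,-)}{f(\eta,-)f(-,\eta')}$.
By supermodularity, $g$ is non-negative and increasing in each argument, and
\[
g(\eta,\zeta')\ge g(\eta,+)+g(+,\zeta')-g(+,+)
\ge g(\eta,\eta')+g(\zeta,\zeta')-g(+,+).
\]
Add $g(\zeta,\eta')\ge0$ to the left-hand side and exponentiate.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:coex}}]
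Let $t$ be given by Lemma~\ref{lem:detect} for $\delta=1/2048$. Take an
equilateral triangle $\Delta'$ of side $R$, and surround it by $t$ further
rows on each side to form a triangle $\Delta$. Fix the boundary spins of
$\Delta$ to $+$, and give a factor $y$ to each $-$ spin adjacent to that
boundary. Away from the corners, each side of $\Delta$ is a rotated copy of
our surface. The \emph{layer} is the set of interior sites of $\Delta$ that
are not interior to $\Delta'$. Below, $G$ refers to the unweighted domain
$\Delta'$.

The \emph{window} of a half-open interval $J$ on a side of $\Delta'$ is the
set of sites of the layer whose nearest point on the boundary of $\Delta'$
lies in $J$. We consider pairs $(J,J')$ with $J$ in the middle third of one
side and $J'$ on another side. Their two windows split the rest of the layer
into two parts. Let $\cZ_{ss'}$ be the total weight when these parts are
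frozen to $s$ and $s'$, and set
\[
m(J,J')=\left(\frac{\cZ_{+-}\,\cZ_{-+}}{\cZ_{++}\,\cZ_{--}}\right)^{1/2}.
\]
By log-supermodularity, $m(J,J')\le1$.

We fix a large constant $M_1$, and then a large integer $l_0$. An interval
has \emph{level} $k$ if its length is $256^kl_0$. It is \emph{admissible} if
$k=0$, or if its distance to the corners of $\Delta'$ is at least $2M_1$
times its length. All constants below are independent of $R$.

\smallskip\noindent\emph{Intervals of level $0$.}
Let $J$ and $J'$ have level $0$, and let $a$ and $b$ be edges with midpoints
in $J$ and $J'$. Both windows have bounded size. By finite energy, up to a
bounded factor we may freeze them too, so that the layer consists of two
connected constant parts which meet the boundary of $\Delta'$ in the two
arcs between $a$ and $b$. Up to another bounded factor, $\cZ_{ss'}$ is then
the product of a function of $s$, a function of $s'$, and the total weight
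of $\Delta'$ with these boundary spins. The first two factors cancel in $m$.
Hence $m(J,J')\ge c\,G(a,b)$, and so
\begin{equation}\label{eq:base}
m(J,J')\ge c\sum_{a\in J,\ b\in J'}G(a,b).
\end{equation}

\smallskip\noindent\emph{Subdivision.}
Let $J$ be admissible of level at least $1$. Cut it into consecutive
intervals $J_1,\dots,J_{256}$ of the level below, which are again
admissible. We claim that
\begin{equation}\label{eq:rec}
m(J,J')\ge\frac14\sum_{i=1}^{256}m(J_i,J').
\end{equation}
The same proof applies to a subdivision of $J'$.

In the window of each $J_i$, place an event $\mathfrak D_i$ given by
Lemma~\ref{lem:detect} with $r=|J_i|/3$. Consider the measure with total
weight $\cZ_{ss}$, and half-discs centred below the midpoint of $J$. Each
dyadic half-annulus between the radii $|J|$ and $M_1|J|$ contains an
$s$-arch with probability at least $c$, whatever the free spins outside it.
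To see this, apply Lemma~\ref{lem:fence} to two overlapping circular arcs.
Each arc runs into one frozen part of the layer, which plays the role of
$\Gamma$. Make the second fence twenty times thinner than the first, so that
the two fences meet, and use FKG.

We choose $M_1$ so that one of these arches exists with probability at least
$3/4$. Inside the outermost one, the law is $\mu^s_{M_1|J|}$ with further
spins frozen to $s$. If $l_0$ is large, all the events $\mathfrak D_i$ then
show $s$ with conditional probability at least $1-512\delta=3/4$.
Altogether, they all show $s$ with probability at least $1/2$.

Number the intervals starting from the first frozen part. Let $\cZ^i_{ss'}$
be the contribution to $\cZ_{ss'}$ of the configurations in which
$\mathfrak D_j$ shows $s$ for all $j<i$ and $s'$ for all $j>i$. We have just
seen that $\cZ^i_{ss}\ge\cZ_{ss}/2$. Apply Lemma~\ref{lem:swap} to the
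marginal weight of the two parts of the layer defined by $(J_i,J')$. The
events $\mathfrak D_j$ with $j<i$ depend only on the first part, and those
with $j>i$ only on the second. Summing over the pairs $(\eta,\eta')$ counted
by $\cZ^i_{++}$ and the pairs $(\zeta,\zeta')$ counted by $\cZ^i_{--}$, we
obtain
\[
\cZ^i_{+-}\,\cZ^i_{-+}\ \ge\ m(J_i,J')^2\,\cZ^i_{++}\,\cZ^i_{--}
\ \ge\ \tfrac14\,m(J_i,J')^2\,\cZ_{++}\,\cZ_{--}.
\]
A configuration contributes to $\cZ^i_{+-}$ for at most two values of $i$,
and similarly for $\cZ^i_{-+}$. By the Cauchy--Schwarz inequality,
\[
2\sqrt{\cZ_{+-}\cZ_{-+}}\ \ge\ \sum_i\sqrt{\cZ^i_{+-}\cZ^i_{-+}}
\ \ge\ \tfrac12\sqrt{\cZ_{++}\cZ_{--}}\,\sum_im(J_i,J').
\]
This is~\eqref{eq:rec}.

\smallskip\noindent\emph{Conclusion.}
Let $J$ and $J'$ be admissible, of levels $k$ and $k'$. Then $4^k$ and
$4^{k'}$ are at most $R^{1/4}$. Iterating~\eqref{eq:rec} down to level $0$
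and using~\eqref{eq:base}, we find
\[
\sum_{a\in J,\ b\in J'}G(a,b)\le C\,4^{k+k'}m(J,J')\le C\sqrt R .
\]
Choose an admissible $J$ of length at least $cR$ in the middle third of one
side. The other two sides can be covered by $O(\log R)$ admissible intervals
$J'$. Summing~\eqref{eq:triangle} over $a\in J$ now gives
\[
cR\le C\sqrt R\,\log R,
\]
which is false for large $R$.
\end{proof}

\end{document}
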